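\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\slope}{\mathsf a}
\newcommand{\Av}{\mathrm E}
\newcommand{\Df}{\mathrm D}
\newcommand{\Mx}{\mathrm M}
\newcommand{\lL}{\lesssim_\Lambda}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dense}{dense}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Sharp Bounds for the Maximal Directional Hilbert Transform]
{Sharp Bounds for the Maximal Directional Hilbert Transform on the Plane}
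\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a set of $N$ directions in the plane, and let $f$ have frequency support in $K$ dyadic annuli. Either number may be infinite. We prove that $\sup_{v\in V}|H_vf|$ obeys a weak $L^2$ bound, and $L^p$ bounds for $2<p<\infty$, with constant $\sqrt{\min\{K,\log (N+1)\}}$. This is sharp for every $V$, $K$ and $p$. The case $K=1$ is the theorem of Lacey and Li. The case $K=\infty$ proves, for the Hilbert transform, a stronger form of a conjecture of Demeter and Di Plinio. We also show that the Lacey--Li theorem for measurable vector fields has an $\ell^q$ valued extension for $q>2$, and none for $q=2$.
\end{abstract}

\maketitle

\section{Introduction, Principal Theorems}

This paper is about the supremum of Hilbert transforms over a set of directions in the plane. For a unit vector $v$ and a nonempty set $V$ of directions, with $v$ and $-v$ identified, put
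\[
H_vf(x)=\text{p.v.}\int_\R f(x-sv)\,\frac{ds}s,\qquad H_Vf=\sup_{v\in V}|H_vf|.
\]
Let $\mathcal A_k=\{2^k\le|\xi|\le2^{k+1}\}$. We say that $f$ \emph{occupies $K$ annuli} if $\widehat f$ is supported in a union of $K$ of the sets $\mathcal A_k$. For $K=\infty$ this is no restriction.

\begin{theorem}\label{t.main}
Let $N=\#V$ and $1\le K\le\infty$, and suppose that $\mu=\min\{K,\log(N+1)\}$ is finite. Every Schwartz function $f$ that occupies $K$ annuli satisfies
\[
\|H_Vf\|_{2,\infty}\le C\sqrt\mu\,\|f\|_2,\qquad
\|H_Vf\|_p\le C_p\sqrt\mu\,\|f\|_p,\quad 2<p<\infty .
\]
For every $V$ and $K$, the factor $\sqrt\mu$ is best possible in each of these inequalities.
\end{theorem}

With $K=1$ and $V$ the whole circle, this is the main theorem of Lacey and Li \cite{LL}, which contains Carleson's theorem \cite{C}. See \cite{BDPR} for its extension to hyperplanes in $\R^n$.

With $K=\infty$, the theorem says that $N\ge2$ directions cost $\sqrt{\log N}$, however they are placed. The lower bound was known, by Karagulyan \cite{Kar} and by \L aba, Marinelli and Pramanik \cite{LMP}. The best upper bound for a general $V$ was $\log N$, which is the sharp bound on strong $L^2$; see Demeter \cite{D}, and Demeter and Di Plinio \cite{DD}. The paper \cite{DD} also gives $\sqrt{\log N}$ for lacunary sets, and the weak $L^2$ bound $\sqrt{\log N}(\log\log N)^6$ for Vargas sets, a class that includes equally spaced directions. It conjectures, for all $V$ and up to powers of $\log\log N$, the bounds $\sqrt{\log N}$ on weak $L^2$ and $(\log N)^{1-1/p}$ on $L^p$. The survey \cite{DP} records the weak $L^2$ bound as open, even for the Hilbert transform. Theorem~\ref{t.main} proves it with no iterated logarithm, and so matches Katz's theorem \cite{Katz} for the directional maximal function. It also shows that the exponent $1-1/p$, which was expected to be sharp, should be $1/2$. The conjecture in \cite{DD} is stated for all H\"ormander--Mikhlin multipliers. We treat only the Hilbert transform.

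The second theorem concerns all annuli and all directions at once.

\begin{theorem}\label{t.vector}
Let $2<q\le p<\infty$. For every measurable unit vector field $v$, and all Schwartz functions $f_k$ with $\widehat{f_k}$ supported in $\mathcal A_k$,
\begin{equation}\label{e.vector}
\Bigl\|\Bigl(\sum_k|H_{v(x)}f_k(x)|^q\Bigr)^{1/q}\Bigr\|_p\le C_{p,q}\Bigl\|\Bigl(\sum_k|f_k|^q\Bigr)^{1/q}\Bigr\|_p .
\end{equation}
For $q=2$ there is no $1<p<\infty$ for which \eqref{e.vector} holds uniformly in $v$.
\end{theorem}

Vector valued single annulus estimates are among the open problems in \cite{DP}. The case $q=2$ is known for fields of one variable \cite{BT}, and for a single scale average in place of $H_v$ \cite{DGTZ}. Our counterexample says nothing about Lipschitz fields, for which a proof of Stein's conjecture has recently been announced \cite{O}. The positive half of Theorem~\ref{t.vector} follows the scheme of Bateman and Thiele \cite{BT}.

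We prove Theorem~\ref{t.main} by expanding the square of the adjoint operator, as in the theorem of Kolmogorov, Seliverstov and Plessner \cite[Ch.~XIII]{Z}. The terms are sorted by density and into trees, as in Fefferman \cite{F} and Lacey and Thiele \cite{LT}. Trees that run through all annuli appear already in \cite{DD}. Ours come from the heavy path decomposition \cite{ST} of the dyadic tree of $V$, so that each direction meets $O(\log N)$ of them. An entropy inequality, which plays the part usually given to the inequality of Chang, Wilson and Wolff \cite{CWW}, bounds each tree. The main new point is that all the ancestors of a tree add up to a function satisfying a Carleson measure condition independent of $N$. The passage to $p>2$ rests on a covering lemma from \cite{BT}. Only classical results are quoted in the proofs.

\section{Definitions and Principal Lemma}\label{s.def}

We write $A\lesssim B$ for $A\le CB$, where $C$ may depend on Lebesgue exponents. The Fourier transform is $\widehat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$, and the \emph{spectrum} of $f$ is the support of $\widehat f$. Hardy--Littlewood maximal operators are denoted by $\Mx$. The letter $t$ stands for a power of $2$, and $\delta$ for a power of $2$ in $(0,1]$. Put $L(\delta)=\log(e/\delta)$.

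We describe directions by slopes, and write $H_a$ for the Hilbert transform along $(1,a)$. With $\theta=\theta(\xi)=-\xi_1/\xi_2$ we have $\xi\cdot(1,a)=\xi_2(a-\theta)$. Fix a set $V\subset\R$ of $N<\infty$ slopes, a measurable map $\slope:\R^2\to V$, and a set $G\subset\R^2$ of finite positive measure. For $J\subset \R$ let $G_J=\{y\in G:\slope(y)\in J\}$, and let $G_a=G_{\{a\}}$.

\begin{definition}\label{d.balls}
A bounded interval $J$ with center $c_J$ determines the norm
\[
\|x\|_J=\sup_{a\in J}|x_2-ax_1|=|x_2-c_Jx_1|+\tfrac12|J||x_1| .
\]
Its open balls $B_J(z,r)$ are called \emph{$J$-balls}, and its distance is $\dist_J$. For an interval $I$, let $\Omega^\delta_I$ be the union of all $J$-balls $B$ with $J\subset I$ and $|G_J\cap B|>\delta|B|$. Put $\Omega^\delta=\Omega_\R^\delta$ and $d^\delta_I(z)=\dist_I(z,\R^2\setminus\Omega^\delta_I)$.
\end{definition}

Thus $|B_J(z,r)|=4r^2/|J|$ and $\Omega^1=\emptyset$. The norm $\|\cdot\|_I$ and the function $d_I^\delta$ increase with $I$. A vertical vector has its Euclidean length in all of these norms.

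Two operators act in the vertical variable:
\[
\Av_tf(x)=\frac1{2t}\int_0^{2t}f(x_1,x_2-s)\,ds,\qquad
\Df_tf(x)=\frac1{2t}\Bigl(\int_0^t-\int_t^{2t}\Bigr)f(x_1,x_2-s)\,ds .
\]
Put $g_{J,t}=\Df_t\one_{G_J}$ and $w_{J,t}=\Av_t\one_{G_J}$, so that $|g_{J,t}|\le w_{J,t}$.

We next define a cutoff. Let $\Theta$ equal $1$ on $[0,4]$, equal $0$ on $[8,\infty)$, and be linear between. Fix a value $\delta_0$ of $\delta$, and for $\alpha>0$ and $a\in\R$ put
\[
\gamma_{\alpha,t,a}(z)=\Theta\bigl(t^{-1}\dist_{[a-\alpha,a+\alpha]}(z,\R^2\setminus\Omega^{\delta_0})\bigr).
\]
This decreases with $\alpha$. Moving $a$ by $h$ changes the norm by a factor of at most $1+|h|/\alpha$, and so $|\partial_a\gamma_{\alpha,t,a}|\lesssim\alpha^{-1}$.

The model operator depends on these data.
\begin{itemize}
\item Numbers $\Lambda\ge2$ and $1\le\kappa\le\Lambda$. We write $A\lL B$ for $A\le C\Lambda^CB$ with $C$ absolute.
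\item A grid $\cD=\{x_0+\varrho2^j[i,i+1):i,j\in\Z,\ |j|\le j_0\}$.
\item Functions $\phi,m$ supported in $(-\frac12,\frac12)$, with $C^{30}$ norms at most $1$, whose supports are at distance at least $1/\Lambda$ from each other.
\end{itemize}
For $I\in\cD$ put $\phi_I(a)=\phi((a-c_I)/|I|)$, define $m_I$ likewise, and put $\gamma_{I,t,a}=\gamma_{|I|/\kappa,t,a}$. If $a\in I$ and $\alpha=|I|/\kappa$, then $\|\cdot\|_I\le\kappa\|\cdot\|_{[a-\alpha,a+\alpha]}$. Hence
\begin{equation}\label{e.gamma}
a\in I,\quad \gamma_{I,t,a}(z)\ne0\qquad\Longrightarrow\qquad d_I^{\delta_0}(z)<8\kappa t .
\end{equation}

Define $\Phi_{I,t}$ by $\widehat{\Phi}_{I,t}(\xi)=m_I(\theta)\rho(t\xi_2)$, where $\rho(s)=s^{50}/(1+s^{100})$. Given $a_0\in I$, use the coordinates
\begin{equation}\label{e.coords}
X=t^{-1}(|I|x_1,\ x_2-a_0x_1),\qquad\text{so that}\quad t|X|\simeq\|x\|_I .
\end{equation}
The dual coordinates $\eta$ satisfy $\eta_2=t\xi_2$ and $\theta=a_0-|I|\eta_1/\eta_2$. Integration by parts gives
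\begin{equation}\label{e.kernel}
\Phi_{I,t}(x)=|I|t^{-2}\Phi^\circ(X),\qquad|\Phi^\circ(X)|+|\partial_1\Phi^\circ(X)|\lesssim(1+|X|)^{-30}.
\end{equation}
If $\phi_I(a_0)\ne0$, then $m_I(a_0)=0$, and $\Phi_{I,t}$ has integral zero on every line of slope $a_0$.

Finally, for a family $\beta=(\beta_{I,t})$ of bounded functions, put
\[
b_{I,t}[\beta]=\beta_{I,t}\sum_{a\in V}\phi_I(a)\gamma_{I,t,a}\,g_{a,t},\qquad u_{I,t}[\beta]=\Phi_{I,t}*b_{I,t}[\beta].
\]
These vanish unless $I$ meets $V$. The Fourier transform of $u_{I,t}[\beta]$ vanishes off $\{\theta\in I\}$.

\begin{lemma}\label{l.model}
Let $\cT$ be a finite set of scales $t$, and $\mu=\min\{\#\cT,\log(N+1)\}$. Then
\[
\sum_{t\in\cT}\Bigl\|\sum_{I\in\cD}u_{I,t}[1]\Bigr\|_2^2\lL\delta_0L(\delta_0)\,\mu\,|G| .
\]
\end{lemma}

The proof is in Sections \ref{s.main} and \ref{s.proofs}.

\section{A Covering Estimate}

Bateman and Thiele \cite[\S3.1]{BT} prove the following estimate with $\delta^{-q}$, for any $q>1$, in place of $\delta^{-1}L(\delta)$. Our proof is a variant of theirs.

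\begin{proposition}\label{p.cover}
For every interval $I$, including $I=\R$, we have $|\Omega_I^\delta|\lesssim\delta^{-1}L(\delta)|G_I|$.
\end{proposition}

\begin{proof}
Replacing $G$ by $G_I$, we may take $I=\R$. Each ball in Definition~\ref{d.balls} lies in a parallelogram $R$ of twice its area, with vertical sides, slope $a$, half length $\lambda$ and half height $h$, such that
\[
E(R)=\{y\in G\cap R:|\slope(y)-a|\le h/\lambda\}
\]
has measure greater than $\delta|R|/2$. It is enough to bound the union of finitely many such $R$.

Go through them in order of decreasing $\lambda$. Let $E^*(R)$ be the part of $E(R)$ not covered by the sets $E(R')$ with $R'$ already selected, and select $R$ if $|E^*(R)|\ge|E(R)|/2$. The sets $E^*(R')$ of the selected $R'$ are disjoint, so $\sum|R'|\lesssim|G|/\delta$.

For a selected $R'$, let $f_{R'}(x_1)\in[0,1]$ be the proportion of the vertical section of $R'$ at $x_1$ that lies in $E^*(R')$. Let $\widetilde R'$ be $R'$ stretched by a factor $3$ along its length, and put
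\[
\Xi(x)=\sum_{R'\text{ selected}}\Mx f_{R'}(x_1)\one_{\widetilde R'}(x).
\]
The mean of $f_{R'}$ over the base of $R'$ is at least $\delta/4$. The weak type inequality and the bound $\Mx f_{R'}\le1$ show that the term for $R'$ has integral $\lesssim L(\delta)|E^*(R')|$. So $\|\Xi\|_1\lesssim L(\delta)|G|$.

Suppose $R$ is rejected. Then $\sum|E^*(R')\cap E(R)|>\delta|R|/4$, where the sum is over the previously selected $R'$ for which this intersection is nonempty. Each has $\lambda'\ge\lambda$ and $|a-a'|\le h/\lambda+h'/\lambda'$. If one of them has $h'\ge h$, then $R\subset7R'$. Otherwise, over each point $x_1$ of the base of $R$, the section of each $\widetilde R'$ lies in the section of $7R$. The integral of $\Xi$ over the latter is then at least
\[
\sum2h'\,\Mx f_{R'}(x_1)\ge\frac1{2\lambda}\sum|E^*(R')\cap R|\ge\frac{\delta h}2 .
\]
So the vertical maximal function of $\Xi$ is $\gtrsim\delta$ on $R$. Its weak type inequality completes the proof.
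\end{proof}

\section{Proof of the Upper Bounds}

We deduce the inequalities of both theorems from Lemma~\ref{l.model}. Let $\varphi\ge0$ be a nonzero even smooth function, supported in $[-\frac12,\frac12]$, with $\widehat\varphi\ge0$. Let $\psi$ be its derivative of order $2n_0+1$, where $n_0\ge50$ is a large absolute constant. Let $\Psi_t$ have multiplier $\widehat\psi(t\xi_2)$, and put
\[
F_t=\Psi_t\sum_{a\in V}H_ag_{a,t}.
\]

\begin{proposition}\label{p.local}
With $\cT$ and $\mu$ as in Lemma~\ref{l.model},
\[
\sum_{t\in\cT}\int_{\R^2\setminus\Omega^{\delta_0}}|F_t|^2\lesssim\delta_0L(\delta_0)\,\mu\,|G| .
\]
\end{proposition}

\begin{proof}
Let $\Psi_{t,a,\alpha}$ have multiplier $\widehat\psi(t\xi_2)\widehat\psi(t\xi_2(a-\theta)/\alpha)$. Since $\widehat\psi$ is odd and $\widehat\varphi\ge0$, the operator $\Psi_tH_a$ is a constant multiple of $\int_0^\infty\Psi_{t,a,\alpha}\,d\alpha/\alpha$. By Minkowski's inequality and a limit, we may replace this integral by a sum over $\alpha=\varrho2^j$, $|j|\le j_0$, provided the bound is uniform in $\varrho$ and $j_0$.

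The kernel of $\Psi_{t,a,\alpha}$ is supported where $\|x\|_{[a-\alpha,a+\alpha]}\le2t$. Off $\Omega^{\delta_0}$, we therefore have $\Psi_{t,a,\alpha}g_{a,t}=\Psi_{t,a,\alpha}(\gamma_{\alpha,t,a}g_{a,t})$. So it suffices to bound
\begin{equation}\label{e.low}
\sum_{t\in\cT}\Bigl\|\sum_\alpha\sum_{a\in V}\Psi_{t,a,\alpha}(\gamma_{\alpha,t,a}g_{a,t})\Bigr\|_2^2 .
\end{equation}

Let $\zeta$ be smooth and supported in $\frac12\le|s|\le2$, with $\sum_n\zeta(2^{-n}s)=1$ for $s\neq0$. Split each multiplier by the factors $\zeta(2^{-n}(a-\theta)/\alpha)$. Fix $n\in\Z$, and put
\[
\kappa=2^{5+\max(n,0)},\qquad\tau=2^n/\kappa,\qquad\Lambda=2^{|n|+8}.
\]
Let $\cD$ be a grid with lengths $\kappa\alpha$, translated by a uniformly random amount up to its largest length. Let $\chi$ be smooth, supported in $(-\frac18,\frac18)$, with integral $1$. For each $a$ and $\alpha$, the expectation of $\sum_{|I|=\kappa\alpha}\tau^{-1}\chi((a-c_I)/\tau|I|)$ is $1$. Insert this sum and fix the grid. In the variables $x=(a-c_I)/|I|$, $y=(\theta-c_I)/|I|$ and $s=t\xi_2$, the multiplier attached to $(I,t,a)$ is
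\[
\mathcal M(x,y,s)=\tau^{-1}\chi(x/\tau)\,\zeta((x-y)/\tau)\,\widehat\psi(s)\,\widehat\psi(\kappa(x-y)s).
\]
It is supported in $|x|\le\tau/8$, $3\tau/8\le|y|\le17\tau/8$.

Put $e(s)=\min(|s|,|s|^{-1})$. Then $|s^i\widehat\psi^{(i)}(s)|\lesssim e(s)^{2n_0+1}$ and $e(s)e(2^ns)\le2^{-|n|}$. So the derivatives of $\mathcal M$ in $(x,y)$ of order at most $100$ are $\lesssim\Lambda^{101}2^{-n_0|n|}\rho(s)$. Expand $\mathcal M$ in a Fourier series in $(x,y)\in[-\frac12,\frac12]^2$. Multiply by smooth cutoffs to $|x|\le\tau/6$ and to $\tau/3\le|y|\le3\tau$ that equal $1$ on its support. This gives
\[
\mathcal M=\sum_{\nu\in\Z^2}\phi^\nu(x)m^\nu(y)\rho^\nu(s),\qquad|\rho^\nu|\lesssim\Lambda^{C}2^{-n_0|n|}(1+|\nu|)^{-3}\rho,
\]
where $\phi^\nu,m^\nu$ are as in Section~\ref{s.def} and $C$ does not depend on $n_0$.

The factor $\rho^\nu(t\xi_2)$ is common to all $I$, so Plancherel's theorem lets us replace it by its majorant. Lemma~\ref{l.model} then shows that the part of \eqref{e.low} indexed by $n$ is $\lesssim2^{(C'-2n_0)|n|}\delta_0L(\delta_0)\mu|G|$, with $C'$ independent of $n_0$. Take $n_0>C'$ and sum the square roots in $n$.
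\end{proof}

Let $S=(\sum_{t\in\cT}|F_t|^2)^{1/2}$. The case $\delta_0=1$ gives $\|S\|_2^2\lesssim\mu|G|$. Propositions \ref{p.cover} and \ref{p.local} give $|\{S>\delta\sqrt\mu\}|\lesssim\delta^{-1}L(\delta)|G|$ for every $\delta$. Therefore
\begin{equation}\label{e.S}
\|S\|_{p'}\lesssim\sqrt\mu\,|G|^{1/p'},\qquad2\le p<\infty .
\end{equation}

Let $Q_t$ have multiplier $\zeta(t\xi_2)$. The multipliers of $\Df_t$ and $\Psi_t$ have no zeros in $0<|t\xi_2|\le2$. So $Q_t=\Df_t^*\Psi_t^*\widetilde Q_t$, where $\widetilde Q_t$ is another smooth Littlewood--Paley operator in $x_2$. Put
\[
T_tf(x)=H_{\slope(x)}\Df_t^*\Psi_t^*f(x),\qquad\text{so that}\quad T_t^*\one_G=-F_t .
\]

\subsection*{The inequalities of Theorem \ref{t.main}}
By \eqref{e.S} and the Littlewood--Paley inequality,
\[
\Bigl|\int_GH_{\slope(x)}\sum_{t\in\cT}Q_tf(x)\,dx\Bigr|\le\int\Bigl(\sum_t|\widetilde Q_tf|^2\Bigr)^{1/2}S\lesssim\sqrt\mu\,\|f\|_p|G|^{1/p'}.
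\]
As $G$ and $\slope$ are arbitrary, $H_V\sum_{t\in\cT}Q_t$ has weak type $(p,p)$ for $2\le p<\infty$, with norm $\lesssim\sqrt\mu$. Interpolation gives the strong type for $p>2$.

For finite $V$, choose coordinates so that neither axis is in $V$. Letting $\cT$ exhaust all scales gives the bound $\sqrt{\log(N+1)}$. If $K<\infty$, use smooth homogeneous multipliers to split $f$ into two parts, with spectra in $|\xi_1|\le2|\xi_2|$ and in $|\xi_2|\le2|\xi_1|$. The first part is reproduced by $\sum_{t\in\cT}Q_t$ with $\#\cT\lesssim K$, and so is the second after exchanging the axes. This gives the bound $\sqrt K$. It extends to infinite $V$ by monotone convergence, because $H_vf(x)$ is continuous in $v$.

\subsection*{The inequality of Theorem \ref{t.vector}}
By Fatou's lemma we may assume that $v$ takes finitely many values, none along an axis. The same splitting, with the Fefferman--Stein maximal inequality, reduces \eqref{e.vector} to the boundedness of $(f_t)\mapsto(T_tf_t)$ on $L^p(\ell^q)$.

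By \eqref{e.S} with $\#\cT=1$, the $T_t$ are uniformly bounded on $L^r$ for $2<r<\infty$. This settles $p=q$. Now fix $G$, and apply Proposition~\ref{p.local} to its subsets, whose exceptional sets lie in those of $G$. We find that $f\mapsto\one_GT_t(f\one_{\R^2\setminus\Omega^\delta})$ has weak $L^2$ norm $\lesssim(\delta L(\delta))^{1/2}$. Interpolating with a large $r$, its norm on $L^q$ is $\lesssim_\epsilon\delta^{1/q-\epsilon}$. The sets $\Omega^{\delta/2}\setminus\Omega^\delta$ partition the plane, so H\"older's inequality and Proposition~\ref{p.cover} give
\begin{align*}
\int_G\|(T_tf_t)\|_{\ell^q}&\lesssim|G|^{1/q'}\sum_\delta\delta^{1/q-\epsilon}|\Omega^{\delta/2}|^{1/q-1/p}\|(f_t)\|_{L^p(\ell^q)}\\
&\lesssim|G|^{1/p'}\|(f_t)\|_{L^p(\ell^q)}\sum_\delta\delta^{1/p-2\epsilon}.
\end{align*}
This is the weak type bound for all $p\ge q$. Interpolation finishes the proof.

\section{The Main Lemmas}\label{s.main}

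We make one reduction in Lemma~\ref{l.model}. Split the lengths in $\cD$ into $O(\log\Lambda)$ classes, so that distinct lengths in a class have ratio greater than $\Lambda$. It suffices to treat one class. Call its intervals \emph{active}, and put $\phi_I=0$ for all other $I$.

For $I\in\cD$, the \emph{density} is
\[
\dense_{I,t}(z)=\sup\Bigl\{4^{-j}\,\frac{|G_{I'}\cap B_{I'}(z,2^jt)|}{|B_{I'}(z,2^jt)|}:\ I'\in\cD,\ I'\subset I,\ j\ge0\Bigr\}.
\]
It increases with $I$. It changes by at most a constant factor when $z$ is moved vertically by at most $2t$. A ball that contains a point outside $\Omega_I^\delta$ is not one of the balls defining $\Omega_I^\delta$. Consequently
\begin{equation}\label{e.dense}
d_I^\delta(z)\le20\kappa t\qquad\Longrightarrow\qquad\dense_{I,r}(z)\le C_0\kappa^2\delta\quad\text{for all dyadic } r\ge t .
\end{equation}

Given $I$, $t$ and $\sigma>0$, let $I^*(z)$ be the largest $I_0\in\cD$ with $I_0\supset I$ and $\dense_{I_0,t}(z)\le\sigma$. Put $I^*(z)=\emptyset$ if there is none. Define
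\[
Z(I,t,\sigma)=\{y\in G:\slope(y)\in I^*(y)\},\qquad W_I(z)=w_{I^*(z),t}(z).
\]

\begin{lemma}[Density Lemma]\label{l.thin}
If $B$ is an $I$-ball of radius at least $t$, then
\[
|Z(I,t,\sigma)\cap B|+\int_BW_I\lesssim\sigma|B| .
\]
If $a_0\in I$, $y\in\R$, and $Q$ is an interval with $|Q|\ge t/|I|$, then $\int_QW_I(s,y+a_0s)\,ds\lesssim\sigma|Q|$.
\end{lemma}

A \emph{chain} $\pi$ is a sequence of intervals of $\cD$, each a child of the next. Its largest interval is $I_\pi$. The \emph{shell} $S_I$ of $I\in\pi$ is $I$ with its child in $\pi$ removed. The smallest interval is its own shell. Put $\mathsf p_I=\#(V\cap S_I)/\#(V\cap I_\pi)$. Shells that miss $V$ are omitted from all sums.

\begin{lemma}[Tree Lemma]\label{l.tree}
Let $\pi$ be a chain with smallest interval $I_-$, and let $\pi'\subset\pi$. For $I\in\pi$ we can write $\Phi_{I,t}=\sum_{j\ge0}2^{-10j}\Phi^j_{I,t}$, with $\Phi^j_{I,t}$ supported in $B_I(0,2^jt)$, so that the following holds. Suppose that the $\beta_{I,t}$ take values in $[0,1]$, vanish where $\dense_{I,t}>\sigma$, and at each point have total variation at most $2$ as $I$ runs through $\pi$. Put $u^j_t=\sum_{I\in\pi'}\Phi^j_{I,t}*b_{I,t}[\beta]$. Then
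\begin{equation}\label{e.tree-many}
\sum_t\|u^j_t\|_2^2\lL\sigma\sum_{I\in\pi}|G_{S_I}|\log\Bigl(1+\frac1{\sigma\mathsf p_I}\Bigr).
\end{equation}
If, for some $t$, all the $\beta_{I,t}$ vanish off an $I_-$-ball $B$ of radius at least $t$, then
\begin{equation}\label{e.tree-one}
\|u^j_t\|_2^2\lL\sigma^2|B| .
\end{equation}
\end{lemma}

The last lemma concerns the particular cutoffs
\[
\beta^\delta_{I,t}=\Theta\bigl(d_I^\delta/2\kappa t\bigr)-\Theta\bigl(d_I^{\delta/2}/2\kappa t\bigr).
\]
By \eqref{e.dense} and the monotonicity of $d_I^\delta$ in $I$ and $\delta$, they satisfy the hypotheses of the Tree Lemma with $\sigma=C_0\kappa^2\delta$.

\begin{lemma}[Carleson Measure Lemma]\label{l.carleson}
Let $I\in\cD$. There are functions $U_t$, whose Fourier transforms agree on $\{\theta\in I\}$ with those of $\sum_{I_0\supsetneq I}u_{I_0,t}[\beta^\delta]$, such that for every open set $O$ of finite measure,
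\[
\sum_{t\in\cT}\int_{\{z\,:\,B_I(z,t)\subset O\}}|U_t|^2\lL\delta^2|O| .
\]
\end{lemma}

We now combine these lemmas to prove the two bounds in Lemma~\ref{l.model}. Intervals with $|G_I|=0$ contribute nothing.

\subsection*{The bound $\log(N+1)$}
If $|G_I|>0$, then $d_I^\delta\to\infty$ as $\delta\to0$. By \eqref{e.gamma}, the sum $\sum_{\delta\le\delta_0}\beta^\delta_{I,t}$ then equals $1$ wherever $b_{I,t}[1]\ne0$. So it suffices to fix $\delta$, write $u_{I,t}=u_{I,t}[\beta^\delta]$, and prove
\begin{equation}\label{e.many}
\sum_{t\in\cT}\Bigl\|\sum_Iu_{I,t}\Bigr\|_2^2\lL\delta L(\delta)\log(N+1)|G| .
\end{equation}

Join each interval of $\cD$ that meets $V$, and is not of the smallest length, to a child containing at least half of its points of $V$. This partitions the intervals meeting $V$ into chains $\pi$. A slope $a\in V$ lies in a nested sequence of tops $I_\pi$. The shell containing $a$ in one of these chains is the top of the next, and has at most half as many points of $V$. So $a$ lies in at most $1+\log_2N$ tops, and the corresponding numbers $\mathsf p_I$ have product at least $1/N$. Writing
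\[
\mathcal E_\pi=\delta\sum_{I\in\pi}|G_{S_I}|\log\bigl(1+(\delta\mathsf p_I)^{-1}\bigr),
\]
we obtain
\begin{equation}\label{e.count}
\sum_\pi|G_{I_\pi}|\lesssim\log(N+1)|G|,\qquad\sum_\pi\mathcal E_\pi\lesssim\delta L(\delta)\log(N+1)|G| .
\end{equation}

Put $u_{\pi,t}=\sum_{I\in\pi}u_{I,t}$, and let $U_{\pi,t}$ be given by Lemma~\ref{l.carleson} for $I_\pi$. Disjoint intervals give orthogonal functions. An interval that contains a member of $\pi$ either belongs to $\pi$ or strictly contains $I_\pi$. Hence
\[
\Bigl\|\sum_Iu_{I,t}\Bigr\|_2^2=\sum_\pi\|u_{\pi,t}\|_2^2+2\operatorname{Re}\sum_\pi\langle u_{\pi,t},U_{\pi,t}\rangle .
\]
The Tree Lemma gives $u_{\pi,t}=\sum_j2^{-10j}u_t^j$ with $\sum_t\|u_t^j\|_2^2\lL\mathcal E_\pi$. By \eqref{e.count}, this takes care of the first sum.

For the second sum, let $a_0$ lie in the smallest interval of $\pi$. Let $\Mx_\pi$ be the strong maximal operator for the directions $(1,a_0)$ and $(0,1)$, and put
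\[
O_j=\bigl\{\Mx_\pi\one_{\Omega_{I_\pi}^{\delta/2}}>c\,4^{-j}\bigr\}
\]
for a small $c>0$. The $L^2$ bound for $\Mx_\pi$ and Proposition~\ref{p.cover} give $|O_j|\lesssim16^j\delta^{-1}L(\delta)|G_{I_\pi}|$. If $u_t^j(z)\ne0$, there are $I\in\pi$ and $z'$ with $\|z-z'\|_I<2^jt$ and $\beta_{I,t}^\delta(z')\ne0$. Then $B_I(z',t)\subset\Omega_I^{\delta/2}\subset\Omega_{I_\pi}^{\delta/2}$, and so
\[
B_{I_\pi}(z,t)\subset B_I(z',2^{j+1}t)\subset O_j .
\]
By Cauchy--Schwarz and Lemma~\ref{l.carleson},
\[
\sum_{t\in\cT}|\langle u_{\pi,t},U_{\pi,t}\rangle|\lL\sum_j2^{-10j}\mathcal E_\pi^{1/2}\,\delta\,|O_j|^{1/2}\lesssim\mathcal E_\pi^{1/2}\bigl(\delta L(\delta)|G_{I_\pi}|\bigr)^{1/2}.
\]
Summing over $\pi$ with Cauchy--Schwarz and \eqref{e.count} proves \eqref{e.many}.

\subsection*{The bound $\#\cT$}
Fix $t$ and drop it from the notation. This time let $\beta_I$ be the indicator of $\{\delta/2<\dense_I\le\delta\}$, and $u_I=u_I[\beta]$. By \eqref{e.gamma} and \eqref{e.dense}, only $\delta\le2C_0\kappa^2\delta_0$ contribute. So it suffices to prove
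\begin{equation}\label{e.one}
\Bigl\|\sum_Iu_I\Bigr\|_2^2\lL\delta|G| .
\end{equation}

Put $Y_I=\sum_{I_0\supset I}u_{I_0}$. We claim that
\begin{equation}\label{e.Y}
\int_B|Y_I|^2\lL\delta^2|B|\qquad\text{for every $I$-ball $B$ of radius at least $t$.}
\end{equation}
Indeed, apply the Tree Lemma to the chain of all $I_0\supset I$. On $B$, the function $u^j$ is unchanged if $\beta$ is restricted to $2^{j+1}B$. Now use \eqref{e.tree-one} and sum in $j$.

Next we select trees, as in the mass lemma of \cite{LT}. For each $j\ge0$, consider the sets $G_{I'}\cap B_{I'}(z,2^jt)$, $I'\in\cD$, of measure greater than $\frac\delta24^j|B_{I'}(z,2^jt)|$. Select a maximal disjoint subfamily greedily, taking smaller $|I'|$ first. Index the selected sets, for all $j$ together, by $T$. There are finitely many. If $T$ comes from $(I',z,j)$, put $I_T=I'$ and $R_T=B_{I'}(z,2^{j+1}t)$. Disjointness gives
\begin{equation}\label{e.tops}
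\sum_T|R_T|\lesssim\delta^{-1}|G| .
\end{equation}

If $\dense_I(z)>\delta/2$, then one of the sets considered has center $z$ and $I'\subset I$. It meets a selected set with the same $j$ and with $|I_T|\le|I'|$. For this $T$ we have $I_T\subset I$ and $z\in R_T$. Order the $T$ in any way. Let $\beta^T_I(z)=\beta_I(z)$ if $T$ is the first with $I_T\subset I$ and $z\in R_T$, and $\beta_I^T(z)=0$ otherwise. Then $\beta=\sum_T\beta^T$. For fixed $T$ and $z$, the intervals $I$ with $\beta_I^T(z)=1$ are consecutive, so the Tree Lemma applies to $\beta^T$ on the chain of all $I\supset I_T$. Expanding the square,
\[
\Bigl\|\sum_Iu_I\Bigr\|_2^2\le2\operatorname{Re}\sum_I\langle u_I,Y_I\rangle\le2\sum_T\Bigl|\sum_{I\supset I_T}\langle u_I[\beta^T],Y_I\rangle\Bigr| .
\]
By \eqref{e.tops}, it is enough to show that each inner sum is $\lL\delta^2|R_T|$.

For an active $I\supset I_T$, let $I^\flat$ be the largest active interval with $I_T\subset I^\flat\subsetneq I$, or $\emptyset$ if there is none. Since $|I^\flat|<|I|/\Lambda$, at least one of $m_I$ and $\phi_I$ vanishes on $I^\flat$.

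Let $\pi'$ consist of the active $I\supset I_T$ for which $m_I$ vanishes on $I^\flat$. For these, $\langle u_I[\beta^T],Y_I\rangle=\langle u_I[\beta^T],Y_{I_T}\rangle$. The Tree Lemma writes $\sum_{I\in\pi'}u_I[\beta^T]$ as $\sum_j2^{-10j}u^j$, where $u^j$ is supported in $2^{j+1}R_T$ and $\|u^j\|_2\lL\delta|R_T|^{1/2}$. With \eqref{e.Y}, this bounds the sum over $\pi'$ by $\lL\delta^2|R_T|$.

For the remaining active $I$, the functions $\phi_I$ live on the disjoint sets $I\setminus I^\flat$. So $\sum_I|b_I[\beta^T]|\le W_{I_T}\one_{R_T}$, with $\sigma=\delta$. The Density Lemma gives $\sum_I\|b_I[\beta^T]\|_1\lesssim\delta|R_T|$. By \eqref{e.kernel} and \eqref{e.Y}, we have $|\langle u_I[\beta^T],Y_I\rangle|\lL\delta\|b_I[\beta^T]\|_1$. This proves \eqref{e.one}. It remains to prove the three lemmas of this section.

\section{Density, Entropy and Carleson Measures}\label{s.proofs}

\subsection*{Proof of Lemma \ref{l.thin}}
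Let $Z=Z(I,t,\sigma)$, and let $R$ be a parallelogram with vertical sides, slope $a_0\in I$, height $t$ and length $t/|I|$. We show that $|Z\cap R|\lesssim\sigma|R|$, assuming as we may that $Z$ meets $R$.

Let $I=I_0\subset I_1\subset\cdots$ be the ancestors of $I$. Bisect the length of $R$ repeatedly, dividing a piece of generation $j$ exactly when it contains a point with $I^*\supsetneq I_j$. The process stops, since $\cD$ has a largest length. On a final piece $R'$ of generation $j$ we have $Z\cap R'\subset G_{I_j}$. The parent of $R'$, or $R$ itself if $j=0$, contains a point $y$ with $\dense_{I_j,t}(y)\le\sigma$. As $R'\subset B_{I_j}(y,4t)$, it follows that $|Z\cap R'|\lesssim\sigma|R'|$. Sum over $R'$.

The density changes by a bounded factor over vertical distances up to $2t$, so $W_I\le\Av_t\one_{Z(I,t,C\sigma)}$. All the assertions now follow by covering with parallelograms $R$. \qed

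\subsection*{An entropy inequality}
The logarithm in the Tree Lemma comes from the next estimate.

\begin{lemma}\label{l.entropy}
For a set $A$ of finite measure and $\varepsilon>0$,
\[
\sum_t\int\frac{|\Df_t\one_A|^2}{\Av_t\one_A+\varepsilon}\le4|A|\log(1+1/\varepsilon).
\]
\end{lemma}

\begin{proof}
Define $\Gamma$ on $[0,1]$ by $\Gamma(0)=\Gamma'(0)=0$ and $\Gamma''(s)=(s+\varepsilon)^{-1}$. Put $w=\Av_t\one_A$ and $g=\Df_t\one_A$. Both $w+g$ and $w-g$ are translates of $\Av_{t/2}\one_A$. So
\[
\int\Gamma(\Av_{t/2}\one_A)-\int\Gamma(\Av_t\one_A)=\int\Bigl(\frac{\Gamma(w+g)+\Gamma(w-g)}2-\Gamma(w)\Bigr)\ge\int\frac{g^2}{4(w+\varepsilon)} .
\]
The left side telescopes in $t$, and $0\le\Gamma(s)\le s\log(1+1/\varepsilon)$.
\end{proof}

\subsection*{Proof of Lemma \ref{l.tree}}
Fix $a_0\in I_-$ and use the coordinates \eqref{e.coords}. Take a smooth partition of unity $(\zeta_j)_{j\ge0}$ adapted to dyadic annuli in $X$, with $\zeta_j$ supported in $B_I(0,2^jt)$. If $\phi_I(a_0)=0$, define $\Phi^j$ from $2^{10j}\zeta_j\Phi^\circ$. Otherwise $\Phi^\circ=\partial_1\Xi$ with $|\Xi|\lesssim(1+|X|)^{-29}$, and we use $2^{10j}\partial_1(\zeta_j\Xi)$. In both cases \eqref{e.kernel} holds for $\Phi^j$ with $10$ in place of $30$. In the second case $\Phi^j$ has integral zero on lines of slope $a_0$.

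Fix $t$ and $j$, and drop them from the notation. Slice the kernels along lines of slope $a_0$ and apply Minkowski's inequality. It suffices to bound $\|\sum_{I\in\pi'}k_I*b_I[\beta]\|_2$, where the convolution is along those lines,
\[
|k_I(s)|+\lambda_I|k_I'(s)|\lesssim\lambda_I^{-1}(1+|s|/\lambda_I)^{-5},\qquad\lambda_I=t/|I|,
\]
and $\int k_I=0$ whenever $\phi_I(a_0)\ne0$. Pairing with $f\in L^2$ produces
\begin{equation}\label{e.pair}
\sum_{I\in\pi}\sum_{a\in V\cap S_I}\int g_a\,P^I_af,\qquad
P^I_af=\sum_{I'\in\pi',\ I'\supset I}\phi_{I'}(a)\beta_{I'}\gamma_{I',t,a}\,(\check k_{I'}*f).
\end{equation}
Here $\check k(s)=k(-s)$, and $P^I_a$ makes sense for all $a\in I$.

Let $I^*(z)$ and $W=W_{I_-}$ be defined from $I_-$, $t$ and $\sigma$. Only intervals $I'\subset I^*(z)$ contribute to $P_a^If(z)$. Put $\lambda(z)=t/|I^*(z)|$. Let $\Mx^*f(z)$ be the supremum of the averages of $|f|$ over segments of slope $a_0$, centered at $z$, of horizontal half length at least $\lambda(z)$. The operator $Pf=\sum_{I\in\pi'}\phi_I(a_0)\check k_I*f$ is bounded on $L^2$ by Plancherel's theorem. Put $\mathcal Vf=\Mx^*f+\Mx^*Pf$. For $I'\in\pi$ with $I'\subset I^*(z)$ we have $|\check k_{I'}*f(z)|\lesssim\Mx^*f(z)$, and also Cotlar's inequality
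\[
\Bigl|\sum_{I''\in\pi',\ I''\subset I'}\phi_{I''}(a_0)\,\check k_{I''}*f(z)\Bigr|\lesssim\mathcal Vf(z).
\]
(The sum differs from a smooth average of $Pf$ at scale $\lambda_{I'}$ by $O(\Mx^*f(z))$.)

We claim that
\begin{equation}\label{e.Pa}
|P^I_af|+|I|\,|\partial_aP^I_af|\lesssim\Lambda\,\mathcal Vf,\qquad a\in I .
\end{equation}
For the first term, replacing $\phi_{I'}(a)$ by $\phi_{I'}(a_0)$ costs $\sum_{I'\supset I}(|I|/|I'|)\Mx^*f$. The remaining coefficients $\beta_{I'}\gamma_{I',t,a}$ have bounded variation in $I'$, so summation by parts and Cotlar's inequality apply. For the second term, use $|\partial_a(\phi_{I'}(a)\gamma_{I',t,a})|\lesssim\Lambda/|I'|$.

Next we bound $\mathcal Vf$. Let $Q$ be a segment of slope $a_0$, with horizontal length $|Q|$. Let $I_Q\supset I_-$ be the smallest interval of $\cD$ with $t/|I_Q|\le|Q|$. At the points of $Q$ where $\lambda(z)\le|Q|$ we have $W=W_{I_Q}$. By the Density Lemma, the integral of $W$ over these points is $\lesssim\sigma|Q|$. The Carleson embedding theorem, applied on each line, gives
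\begin{equation}\label{e.embed}
\int_{\{I^*\neq\emptyset\}}(W+\sigma)(\mathcal Vf)^2\lesssim\sigma\|f\|_2^2 .
\end{equation}

We now merge the slopes in each shell. Let $e_I$ be the left endpoint of $I$, and $S_I(s)=S_I\cap[e_I+s|I|,\infty)$. By the fundamental theorem of calculus,
\[
\sum_{a\in V\cap S_I}g_aP_a^If=g_{S_I}P^I_{e_I}f+\int_0^1g_{S_I(s)}\,|I|\,\partial_aP_a^If\big|_{a=e_I+s|I|}\,ds .
\]
Let $\nu$ be Lebesgue measure on $[0,1]$ plus a unit mass at $0$. Let $E_I$ be the set of $z$ where $I\subset I^*(z)$ and some $\beta_{I'}(z)\ne0$. By \eqref{e.Pa}, the absolute value of the sum in \eqref{e.pair} is at most
\[
C\Lambda\sum_{I\in\pi}\int\!\!\int_{E_I}|g_{S_I(s)}|\,\mathcal Vf\,dz\,d\nu(s).
\]
We have $\sum_I\one_{E_I}(w_{S_I(s)}+\sigma\mathsf p_I)\le W+\sigma$. So Cauchy--Schwarz and \eqref{e.embed} yield
\[
\|u_t^j\|_2^2\lL\sigma\sum_{I\in\pi}\int\!\!\int_{E_I}\frac{|g_{S_I(s),t}|^2}{w_{S_I(s),t}+\sigma\mathsf p_I}\,dz\,d\nu(s).
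\]
Summing in $t$ by Lemma~\ref{l.entropy} gives \eqref{e.tree-many}. For \eqref{e.tree-one}, note that the integrand is at most $w_{S_I,t}$. So the right side is at most $2\sigma\int_BW\lesssim\sigma^2|B|$. \qed

\subsection*{Proof of Lemma \ref{l.carleson}}
Let $\widetilde m$ be a smooth bump adapted to $3I$ and equal to $1$ on $I$. Define $U_t$ by applying the multiplier $\widetilde m(\theta)$ to $\sum_{I_0\supsetneq I}u_{I_0,t}[\beta^\delta]$. Fix $a_0\in I$, and write
\[
\widetilde m\,m_{I_0}=m_{I_0}(a_0)\,\widetilde m+\frac{|I|}{|I_0|}\,\widetilde m_{I_0},
\]
where the $\widetilde m_{I_0}$ are bumps uniformly adapted to $3I$, in $C^{30}$. If $m_{I_0}(a_0)\phi_{I_0}(a)\ne0$, then $|I_0|/\Lambda\le|a-a_0|<|I_0|$. So for each $a$ this happens for at most one active $I_0$.

Since $\sum_{I_0}|I|/|I_0|\le1$, it suffices to prove the estimate for functions of the form
\[
U_t=K_t*\sum_{a\in V}c_t(\cdot,a)g_{a,t},\qquad c_t(z,a)=c(a)\,\beta^\delta_{I(a),t}(z)\,\gamma_{I(a),t,a}(z).
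\]
Here $|c(a)|\le1$, and if $c(a)\neq0$ then $a\in I(a)\supsetneq I$. The transform $\widehat K_t$ is $\rho(t\xi_2)$ times a bump in $\theta$ adapted to $3I$, so $K_t$ obeys \eqref{e.kernel}. Neither $c(a)$ nor $I(a)$ depends on $t$. This is where the dilation invariance of the Hilbert kernel is used.

By a Whitney decomposition of $O$ in the norm $\|\cdot\|_I$, it is enough to prove
\begin{equation}\label{e.ball}
\sum_{t_0\le t\le r}\int_B|U_t|^2\lesssim\sigma^2|B|,\qquad\sigma=C_0\kappa^2\delta,
\end{equation}
for each $I$-ball $B$ of dyadic radius $r$, where $t_0=\min\cT$. For $y\in G$ put
\[
h_t(y)=c_t(y,\slope(y)),\qquad o_t(y)=\sup_{0\le s\le2t}\bigl|c_t(y+(0,s),\slope(y))-c_t(y,\slope(y))\bigr|,
\]
and put both equal to $0$ off $G$. Then
\[
\Bigl|\sum_ac_t(\cdot,a)g_{a,t}-\Df_th_t\Bigr|\le\Av_to_t .
\]
The function $c_t(\cdot,a)$ is built from three factors $\Theta(d/\tau t)$, in which $\tau\ge1$ and $d$ are independent of $t$, and $d$ is $1$-Lipschitz in the vertical variable. Such a factor is monotone in $t$. It is constant on the vertical segment of length $2t$ above $y$ unless $2\le d(y)/\tau t\le10$. Therefore
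\begin{equation}\label{e.var}
\sum_t\bigl(|h_t-h_{t/2}|+o_t\bigr)\lesssim1 .
\end{equation}
By \eqref{e.dense}, both $h_t$ and $o_t$ vanish off $Z(I,t',\sigma)$ for every $t'\ge t$. So by the Density Lemma, their absolute values have averages $\lesssim\sigma$ over all $I$-balls of radius at least $t$.

The parts of $h_t$ and $o_t$ outside $4B$ therefore contribute $O(\sigma t/r)$ to $U_t$ on $B$, which is acceptable. We may now restrict $h_t$ and $o_t$ to $4B$. For $t\le r$ they then live on the set $Z(I,r,\sigma)\cap4B$, of measure $\lesssim\sigma|B|$. The function $|K_t|*\Av_to_t$ is $\lesssim\sigma$, and has integral $\lesssim\|o_t\|_1$. By \eqref{e.var},
\[
\sum_{t_0\le t\le r}\bigl\||K_t|*\Av_to_t\bigr\|_2^2\lesssim\sigma\sum_{t_0\le t\le r}\|o_t\|_1\lesssim\sigma^2|B| .
\]

For the main term, let $P_t$ have multiplier $(1+|\eta|^2)^{-5}$, in the coordinates $\eta$ dual to \eqref{e.coords}. Its kernel is even, positive, and decays exponentially in $X$. Also $|\widehat K_t|^2\lesssim\min(|\eta|,|\eta|^{-1})^{100}$, which is at most a constant times the multiplier of $P_t-P_{2t}$. Redefine $h_{t_0/2}=0$. Plancherel's theorem and summation by parts give
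\begin{align*}
\sum_{t_0\le t\le r}\|K_t*\Df_th_t\|_2^2&\lesssim\sum_{t_0\le t\le r}\langle(P_t-P_{2t})h_t,h_t\rangle\\
&\le\sum_{t_0\le t\le r}\bigl(\langle P_th_t,h_t\rangle-\langle P_th_{t/2},h_{t/2}\rangle\bigr)\\
&\le\sum_{t_0\le t\le r}\int|h_t-h_{t/2}|\,P_t\bigl(|h_t|+|h_{t/2}|\bigr).
\end{align*}
The last factor is $\lesssim\sigma$. By \eqref{e.var}, the total is $\lesssim\sigma^2|B|$. This proves \eqref{e.ball}. \qed

\section{Examples}

\subsection*{Sharpness of Theorem \ref{t.main}}
We adapt Karagulyan's construction \cite{Kar} so as to count the annuli. The case $N=1$ is trivial. Otherwise let $n=\min\{K,\lfloor\log_2N\rfloor\}\simeq\mu$. After a rotation, take $2^n$ slopes $a_{\omega'}$ from $V$, indexed in increasing lexicographic order by $\omega'\in\{\pm1\}^n$.

For a word $\omega$ of length $j-1<n$, choose $\theta_\omega$ strictly between the slopes whose words begin with $(\omega,-1)$ and those whose words begin with $(\omega,+1)$. Take $\xi_\omega$ in the upper half plane with $\theta(\xi_\omega)=\theta_\omega$ and $|\xi_\omega|=\frac32R_j$. The $R_j$ are powers of $2$, chosen to increase very rapidly.

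Let $P$ be a Fej\'er mean of $\one_{\{\sin s>0\}}$, so that $0\le P\le1$ and $P(s)+P(-s)=1$. Take its degree so large that $P^2+(1-P)^2$ has mean at least $1-\frac1{2n}$, and $(2P(s)-1)\sin s$ has mean at least $\frac12$. Define $\chi_\emptyset=1$ and $\chi_{(\omega,\pm1)}(x)=\chi_\omega(x)P(\pm\xi_\omega\cdot x)$. The $\chi_\omega$ of each length are nonnegative and sum to $1$. Fix a nonzero Schwartz function $\varphi\ge0$ with spectrum in the unit ball, and put
\[
f=\varphi\sum_{j=1}^n\sum_{|\omega|=j-1}\chi_\omega\cos(\xi_\omega\cdot x).
\]
The $j$th term is bounded by $\varphi$ and has spectrum in $R_j\le|\xi|\le2R_j$. So $f$ occupies $n$ annuli, and $\|f\|_p\lesssim\sqrt n$ by the Littlewood--Paley inequality. Moreover,
\[
H_{a_{\omega'}}f=\pi\varphi\sum_\omega\sgn(a_{\omega'}-\theta_\omega)\,\chi_\omega\sin(\xi_\omega\cdot x).
\]

For a fixed $\omega$, the sum $\sum_{|\omega'|=n}\chi_{\omega'}\sgn(a_{\omega'}-\theta_\omega)$ equals $\chi_\omega(2P(\xi_\omega\cdot x)-1)$ plus a signed sum of the other $\chi_{\omega''}$ with $|\omega''|=|\omega|$. The latter has frequencies much smaller than $|\xi_\omega|$, and drops out on integration. Hence
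\[
\int\varphi\,H_Vf\ge\int\varphi\sum_{|\omega'|=n}\chi_{\omega'}H_{a_{\omega'}}f\ge\frac\pi2\sum_{j=1}^n\sum_{|\omega|=j-1}\int\varphi^2\chi_\omega^2\ge\frac\pi2\sum_{j=1}^n\Bigl(1-\frac1{2n}\Bigr)^{j-1}\int\varphi^2 .
\]
Thus $\|H_Vf\|_{p,\infty}\gtrsim n\gtrsim\sqrt n\,\|f\|_p$ for every $1<p<\infty$.

\subsection*{Failure of \eqref{e.vector} for $q=2$}
We begin with Christ's example from \cite{LL}. Let $\widehat g_0\ge0$ be smooth, supported in a small ball about $(0,\frac32)$, and positive at its center. For small $|a|$ and large $x_1$,
\[
H_ag_0(x_1,ax_1)=x_1^{-1}\int g_0(s,as)\,ds+O(x_1^{-2}),
\]
and the integral is bounded away from zero. So $\sup_{|a|<1}|H_ag_0|\notin L^2$.

Given $B>0$, choose a finite set $A\subset(-1,1)$ of irrational slopes with $\int\max_{a\in A}|H_ag_0|^2>2B\int|g_0|^2$. Let $g$ be the periodization of $g_0$ over $\ell\Z^2$. It is a trigonometric polynomial, and none of its frequencies has $\theta\in A$. As $\ell\to\infty$, we have $H_ag\to H_ag_0$ pointwise, and the integral of $|g|^2$ over a period tends to $\int|g_0|^2$. So for large $\ell$, the mean $\mathsf m$ of $|g|^2$ and the mean $\mathsf m'$ of $\max_{a\in A}|H_ag|^2$ satisfy $\mathsf m'\ge B\mathsf m$. Let $\mathsf b(y)\in A$ be a periodic measurable choice of a slope attaining the maximum at $y$.

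We superpose $n$ nearly independent copies of $g$. For a word $\omega=(a_1,\dots,a_{j-1})$ with letters in $A$, put
\[
s_\omega=\sum_{i<j}\epsilon^ia_i,\qquad L_\omega x=R_j(\epsilon^jx_1,\ x_2-s_\omega x_1),
\]
where $R_j$ is a large power of $2$. A frequency $\xi$ of $g$ becomes a frequency of $g\circ L_\omega$ with $\theta=s_\omega+\epsilon^j\theta(\xi)$. Fix $\epsilon$ small, depending on $g$ and $A$. Then these frequencies have modulus close to $\frac32R_j$. None of them has $\theta=s_{\omega'}$ for a word $\omega'$ of length $n$. If $\omega'$ begins with $(\omega,a_j)$, then
\[
H_{s_{\omega'}}(g\circ L_\omega)=(H_{a_j}g)\circ L_\omega .
\]

On the unit square $Q$, define inductively
\[
Y_j(x)=L_{(a_1(x),\dots,a_{j-1}(x))}x,\qquad a_j(x)=\mathsf b(Y_j(x)).
\]
Let $v(x)$ have slope $s_{(a_1(x),\dots,a_n(x))}$ on $Q$, and extend it arbitrarily. Put $X_j=|g(Y_j)|^2$ and $X'_j=\max_{a\in A}|H_ag(Y_j)|^2$.

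The $R_j$ are chosen in turn. Given $R_1,\dots,R_{j-1}$, let $Q_\omega$ be the part of $Q$ where $(a_1,\dots,a_{j-1})=\omega$. Take Schwartz functions $\chi_\omega$ with compact spectrum and $\sum_\omega\|\chi_\omega-\one_{Q_\omega}\|_p\le1/n$. Put
\[
f_j=\sum_{|\omega|=j-1}\chi_\omega\cdot(g\circ L_\omega).
\]
For large $R_j$, the spectrum of $f_j$ lies in $R_j\le|\xi|\le2R_j$, and $H_v$ commutes with the factors $\chi_\omega$ on $Q$. It follows that
\[
\bigl\||f_j|-\one_Q\sqrt{X_j}\bigr\|_p+\bigl\||H_vf_j|-\sqrt{X_j'}\bigr\|_{L^p(Q)}\le C_g/n .
\]
As $R_j\to\infty$, the functions $X_j$ and $X_j'$ tend weakly to $\mathsf m$ and $\mathsf m'$. So we may also require that $|\int_Q(X_i-\mathsf m)(X_j-\mathsf m)|\le1/n$ for $i<j$, and likewise for $X'$.

Now let $n\to\infty$. The averages $\frac1n\sum X_j$ and $\frac1n\sum X_j'$ are uniformly bounded, and tend to $\mathsf m$ and $\mathsf m'$ in $L^2(Q)$. Hence $\|(\sum|f_j|^2)^{1/2}\|_p=(1+o(1))\sqrt{n\mathsf m}$, while $\|(\sum|H_vf_j|^2)^{1/2}\|_p\ge(1+o(1))\sqrt{n\mathsf m'}$. The constant in \eqref{e.vector} with $q=2$ is therefore at least $\sqrt B$, and $B$ was arbitrary.

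\begin{thebibliography}{99}

\bibitem{BDPR} O.~Bakas, F.~Di Plinio, I.~Parissis and L.~Roncal, \emph{Singular integrals along variable codimension one subspaces}, Ars Inven. Anal. (2024), Paper No.~2.

\bibitem{BT} M.~Bateman and C.~Thiele, \emph{$L^p$ estimates for the Hilbert transforms along a one-variable vector field}, Anal. PDE \textbf{6} (2013), 1577--1600.

\bibitem{C} L.~Carleson, \emph{On convergence and growth of partial sums of Fourier series}, Acta Math. \textbf{116} (1966), 135--157.

\bibitem{CWW} S.-Y.~A. Chang, J.~M. Wilson and T.~H. Wolff, \emph{Some weighted norm inequalities concerning the Schr\"odinger operators}, Comment. Math. Helv. \textbf{60} (1985), 217--246.

\bibitem{D} C.~Demeter, \emph{Singular integrals along $N$ directions in $\R^2$}, Proc. Amer. Math. Soc. \textbf{138} (2010), 4433--4442.

\bibitem{DD} C.~Demeter and F.~Di Plinio, \emph{Logarithmic $L^p$ bounds for maximal directional singular integrals in the plane}, J. Geom. Anal. \textbf{24} (2014), 375--416.

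\bibitem{DGTZ} F.~Di Plinio, S.~Guo, C.~Thiele and P.~Zorin-Kranich, \emph{Square functions for bi-Lipschitz maps and directional operators}, J. Funct. Anal. \textbf{275} (2018), 2015--2058.

\bibitem{DP} F.~Di Plinio and I.~Parissis, \emph{Maximal directional singular integrals}, arXiv:2610.02483 (2026).

\bibitem{F} C.~Fefferman, \emph{Pointwise convergence of Fourier series}, Ann. of Math. (2) \textbf{98} (1973), 551--571.

\bibitem{Kar} G.~A. Karagulyan, \emph{On unboundedness of maximal operators for directional Hilbert transforms}, Proc. Amer. Math. Soc. \textbf{135} (2007), 3133--3141.

\bibitem{Katz} N.~H. Katz, \emph{Maximal operators over arbitrary sets of directions}, Duke Math. J. \textbf{97} (1999), 67--79.

\bibitem{LMP} I.~\L aba, A.~Marinelli and M.~Pramanik, \emph{On the maximal directional Hilbert transform}, Anal. Math. \textbf{45} (2019), 535--568.

\bibitem{LL} M.~T. Lacey and X.~Li, \emph{Maximal theorems for the directional Hilbert transform on the plane}, Trans. Amer. Math. Soc. \textbf{358} (2006), 4099--4117.

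\bibitem{LT} M.~T. Lacey and C.~Thiele, \emph{A proof of boundedness of the Carleson operator}, Math. Res. Lett. \textbf{7} (2000), 361--370.

\bibitem{O} OpenAI, \emph{A uniform Hilbert transform estimate for Lipschitz directions}, preprint (2026), github.com/openai/math.

\bibitem{ST} D.~D. Sleator and R.~E. Tarjan, \emph{A data structure for dynamic trees}, J. Comput. System Sci. \textbf{26} (1983), 362--391.

\bibitem{Z} A.~Zygmund, \emph{Trigonometric series}, Vol.~II, 2nd ed., Cambridge Univ. Press, 1959.

\end{thebibliography}

\end{document}
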